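# The Bai–Yin theorem from one-dimensional marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bai–Yin theorem, with its exact constants, for isotropic random vectors with arbitrarily dependent coordinates. The hypotheses concern only the Euclidean norm and the tails of one-dimensional marginals. Under these hypotheses we find a necessary and sufficient condition for the largest eigenvalue to converge to the Marchenko–Pastur edge. The method gives a dimension-free no-outlier theorem for sums of i.i.d. heavy-tailed matrices of bounded rank. It also extends the Bai–Silverstein theorem and strong asymptotic freeness to dependent coordinates.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent copies of a random vector $X\in\mathbb C^d$, and let $S=n^{-1}\sum_i X_iX_i^*$. All objects may depend on $n$. We write "whp" for "with probability tending to one", and $1$ for identity matrices.

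### Previous results

Suppose $d/n\to\rho$. For i.i.d. standardized coordinates with a fourth moment, the extreme eigenvalues of $S$ converge to $\lambda_\pm=(1\pm\sqrt\rho)^2$, the lower one when $\rho\le1$ [YBK, BY]. Bai and Silverstein [BS] excluded outliers for linear images of such vectors. For dependent coordinates there are two lines of work.

*Assumptions on marginals, with unspecified constants.* After [ALPT, MP, GLPT], Tikhomirov [Ti] proved
$$\|S-1\|\le C\big(\max_i\|X_i\|^2/n+\sqrt{d/n}\big)$$
whp for isotropic vectors whose marginals have bounded $4+\varepsilon$ moments. Dimension-free forms are in [AZ, JMSW]. These bounds do not locate the edges.

*Exact constants, with assumptions on all quadratic forms.* Chafaï and Tikhomirov [CT] obtained the upper edge assuming
$$\mathbb P(\|\Pi X\|^2-k\ge u)\le o(k)/u^2\qquad(u\ge o(k))$$
for every projection $\Pi$ of every rank $k$. They asked about non-identity covariances. The recent papers [FMPW, MM, CL] prove local laws, absence of outliers and Tracy–Widom fluctuations under quantitative concentration of all quadratic forms.

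The universality theory of [BvH] does not give the edges here, because it needs summands of small norm.

This leaves the question whether the exact limits follow from assumptions on the marginals and the norm alone. To my knowledge it was open even for isotropic sub-Gaussian vectors on the sphere.

### New results

Our assumptions are that, for some fixed $p>2$ and $K$, and for every $\varepsilon>0$,
$$\sup_{\|v\|=1}\|X^*v\|_{L^p}\le K,\qquad \sup_{\|v\|=1}\mathbb P(|X^*v|>\varepsilon\sqrt n)=o(n^{-2}).\tag{M}$$
They hold if the variables $|X^*v|^4$ are uniformly integrable.

**Theorem 1.** Assume (M), $\mathbb EXX^*=1$, $d/n\to\rho\in(0,\infty)$, and $\|X\|^2/d\to1$ in probability. Put
$$a=\max\Big\{\sqrt\rho,\ \max_i\frac{\|X_i\|^2}{n}-\rho\Big\},\qquad \Phi(\alpha)=1+\rho+\alpha+\frac\rho\alpha .$$
The empirical spectral distribution of $S$ converges to the Marchenko–Pastur law, and the following hold. All limits are in probability.

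1. $\lambda_{\max}(S)\to(1+\sqrt\rho)^2$ if and only if $a\to\sqrt\rho$.
2. If $a$ is bounded in probability, then $\lambda_{\max}(S)-\Phi(a)\to0$.
3. If $\rho\le1$, then $\lambda_{\min}(S)\to(1-\sqrt\rho)^2$.

In particular, the Bai–Yin limits hold for every isotropic vector with $\|X\|=\sqrt d$ whose marginals have bounded $4+\varepsilon$ moments.

*Quadratic forms need not concentrate.* Take a fixed number of rank-$d/2$ projections with average $1/2$. Pick one at random, and let $X$ be uniform on the sphere of radius $\sqrt d$ in its range. Theorem 1 applies, while the hypotheses of [CT, FMPW, MM, CL] fail.

*The rate in (M) cannot be weakened to $O(n^{-2})$.* Let $X$ consist of 4-wise independent signs on a sample space of size $O(d^2)$ [ABI]. Then $\|X\|=\sqrt d$ and the marginals have bounded fourth moments. Two samples coincide with probability bounded below. In that event $\lambda_{\max}(S)\ge2d/n$, and $2\rho>\lambda_+$ for $\rho\ge6$.

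For the general result, fix $r,R,K$ and $p>2$. Call a random $d\times r$ matrix $x$ **admissible** if $\|x\|\le R$ and, for every $\varepsilon>0$,
$$\sup_{\|v\|=1}\big\|\,\|x^*v\|\,\big\|_{L^p}\le \frac K{\sqrt n},\qquad \sup_{\|v\|=1}\mathbb P(\|x^*v\|>\varepsilon)=o(n^{-2}).$$
Let $s$ be a random diagonal $r\times r$ sign matrix, which may depend on $x$, and put $W=xsx^*$. Let $A$ be deterministic and Hermitian with $\|A\|=O(1)$. For independent copies $(x_i,s_i)$, define
$$H_m=A+\sum_{i\le m}W_i,\quad H=H_n,\quad t(Z)=W(1-ZW)^{-1},\quad T(Z)=n\mathbb E\,t(Z).$$

**Theorem 2.** Let $x$ be admissible, with $d$ arbitrary. For $\operatorname{Im}z>0$, the equation
$$Z^{-1}=z-A-T(Z)\tag{D}$$
has a unique solution $Z(z)$ with $\operatorname{Im}Z\prec0$, and $\|\mathbb E(z-H)^{-1}-Z(z)\|\to0$. There is a probability measure $\mu_n$ with $d^{-1}\operatorname{tr}Z(z)=\int(z-\lambda)^{-1}\mu_n(d\lambda)$. For every $\varepsilon>0$, whp,
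$$\operatorname{spec}H\subset\operatorname{supp}\mu_n+[-\varepsilon,\varepsilon].$$

Equation (D) describes an operator-valued compound free Poisson element [Sp].

**Theorem 3.** Assume (M) and $d=O(n)$, and put $\Sigma=\mathbb EXX^*$. Suppose that for each fixed integer $k\ge0$,
$$n^{-1}\max_i|X_i^*\Sigma^kX_i-\operatorname{tr}\Sigma^{k+1}|\to0\quad\text{in probability}.$$
Then for every $\varepsilon>0$, whp, all eigenvalues of $S$ lie within $\varepsilon$ of the support of the deformed Marchenko–Pastur law of $(\Sigma,d/n)$.

**Theorem 4.** In Theorem 1, suppose also that $\max_i|\|X_i\|^2/d-1|\to0$ in probability. Let $S_1,\dots,S_k$ be independent copies of $S$. Let $\pi_1,\dots,\pi_k$ be free Marchenko–Pastur elements of ratio $\rho$, with respect to a faithful trace $\varphi$. Then $\|q(S_1,\dots,S_k)\|\to\|q(\pi_1,\dots,\pi_k)\|$ in probability for every noncommutative polynomial $q$.

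For Gaussian Wishart matrices, Theorem 4 is due to [CD].

Our results give no rates. The condition of [CT] directly gives (M) only with $O(n^{-2})$, so we do not claim to contain their theorem at that borderline. Their lower-edge theorem also allows heavier marginal tails.

### Method

We start from the idea of Jirak, Minsker, Shen and Wahl [JMSW]. They truncate, bound the small part by a Bernstein-type inequality, and show that the rest costs no more than one large summand. They then combine the resulting Fuk–Nagaev bounds with Tikhomirov-type estimates.

We apply this scheme to resolvent entries and to rows of Gram matrices, where it gives failure probability $o(1/n)$ and so controls all samples at once. It follows that a block of $\delta n$ samples is nearly orthogonal for any bounded form independent of the block. Removing one block at a time then yields an identity that no outlying eigenvector can satisfy.

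## 2. Heavy-tail estimates

We may assume $2<p\le4$. Constants $C,c>0$ do not depend on $n$ or $d$. Matrix errors are measured in operator norm.

The lemmas hold for arbitrary sequences. By choosing nearly worst sequences, they hold uniformly in deterministic parameters obeying the stated bounds, so we may apply them conditionally.

For any random $r\times r$ matrix $\phi$, the moment bound on $x$ and Hölder's inequality give
$$\|n\mathbb E[x\phi x^*]\|\le K^2\big\|\,\|\phi\|\,\big\|_{L^{p/(p-2)}}.\tag{1}$$
The right side is $o(1)$ if $\phi$ is bounded and tends to zero in probability.

We use two published inequalities.

* **Freedman [Fr].** Suppose a real martingale starts at $0$, has increments bounded by $b$, and has predictable quadratic variation at most $v$. Then it exceeds $\varepsilon$ in modulus with probability at most $2(ev/(b\varepsilon))^{\varepsilon/b}$.
* **Tikhomirov [Ti, Theorem 1].** Let $U_1,\dots,U_N\in\mathbb R^l$ be i.i.d., centered and isotropic, with marginals of $L^p$ norm at most $K$, and let $N\ge2l$. With probability at least $1-1/l$,
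$$\Big\|\frac1N\sum_i U_iU_i^{\mathsf T}-1\Big\|\le C_{p,K}\Big(\frac{\max_i\|U_i\|^2}N+(l/N)^{c_p}\Big).$$
We have absorbed a logarithm into the exponent $c_p\in(0,1/2]$.

**Lemma 5 (Fuk–Nagaev bound).** Let $x$ be admissible and $m\le n$. Let $\mathbb E_k$ denote conditioning on the first $k$ samples. Suppose
$$|\xi_k|\le C(\|x_k^*u_k\|^2+\|x_k^*v_k\|^2),$$
where $u_k,v_k$ have norm at most one and are functions of the samples other than the $k$th. Then for every $\varepsilon>0$,
$$\mathbb P\Big(\Big|\sum_{k\le m}(\mathbb E_k-\mathbb E_{k-1})\xi_k\Big|>\varepsilon\Big)=o(1/n).$$

*Proof.* We may assume $\xi_k$ is real. Put $\alpha=p/2-1$. Conditioning on the other samples gives
$$|\xi_k|\le C,\qquad \sum_k\mathbb E_{k-1}\xi_k^2\le Cn^{-\alpha},\qquad \mathbb P(|\xi_k|>h)=o(n^{-2})$$
for every fixed $h>0$. Split $\xi_k$ according to whether $|\xi_k|\le h$, where $h=\alpha\varepsilon/8$.

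The martingale formed from the large parts has expected modulus $o(1/n)$, so Markov's inequality handles it. By Freedman's inequality, the martingale formed from the small parts exceeds $\varepsilon/2$ in modulus with probability $O((n^{-\alpha})^{\varepsilon/(4h)})=O(n^{-2})$. ∎

**Lemma 6.** Let $y_1,\dots,y_N\in\mathbb C^{k\times r}$ be i.i.d., with $N\ge4k$ and $\|y\|\le b$. Suppose $\|y^*v\|$ has $L^p$ norm at most $\sigma/\sqrt N$ for all unit $v$. With probability at least $1-r/k$,
$$\Big\|\sum_i(y_iy_i^*-\mathbb Eyy^*)\Big\|\le C_{p,r}\big(b^2+b\sigma+\sigma^2(k/N)^{c_p}\big).$$

*Proof.* Treat the columns separately and take real and imaginary parts. It then suffices to consider vectors in $\mathbb R^l$, $l=2k$, with failure probability $2/l$.

Put $U=\sqrt Ny/\sigma$ and $\Sigma=\mathbb EUU^{\mathsf T}\preceq1$. Let $U'=\epsilon U+(1-\Sigma)^{1/2}\xi$, where $\epsilon$ and the coordinates of $\xi$ are independent signs. Then $U'$ is centered and isotropic, its marginals have $L^p$ norm at most $C_p$, and $\|U'\|^2\le2Nb^2/\sigma^2+2l$.

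Write $\widehat\Sigma,\widehat\Sigma'$ for the two sample second-moment matrices. By Tikhomirov's theorem, with probability at least $1-1/l$,
$$\|\widehat\Sigma'-1\|\le\beta:=C_p\big(b^2/\sigma^2+(l/N)^{c_p}\big).$$
Given the $U_i$, choose a unit $v$ with $|v^{\mathsf T}(\widehat\Sigma-\Sigma)v|=\|\widehat\Sigma-\Sigma\|$. Conditionally, $v^{\mathsf T}(\widehat\Sigma'-1)v$ has mean $v^{\mathsf T}(\widehat\Sigma-\Sigma)v$ and variance at most $\omega^2=4b^2/\sigma^2+2/N$. Chebyshev's inequality therefore gives
$$\mathbb P(\|\widehat\Sigma-\Sigma\|>\beta+\sqrt2\,\omega)\le2/l.$$
Multiplying by $\sigma^2$ proves the lemma. ∎

**Lemma 7 (small blocks are nearly orthogonal).** Let $x$ be admissible and fix $\delta\in(0,1]$. Let $m\le\delta n$, $V=(x_1,\dots,x_m)$ and $\sigma=K\sqrt\delta$. For deterministic $B$ with $\|B\|\le1$, whp,
$$\|V\|\le R+C_{p,r}\sigma,\qquad \|V^*BV-\operatorname{diag}(x_i^*Bx_i)\|\le C_{p,r}\,\sigma(R+\sigma).$$

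*Proof.* By passing to submatrices, assume $m=\lfloor\delta n\rfloor$. Fix a partition $\{1,\dots,m\}=I\sqcup J$, and let $V_I,V_J$ be the corresponding submatrices.

For $j\in J$, condition on $x_j$. Then $\sum_{i\in I}\|x_i^*Bx_j\|_{\rm HS}^2$ has mean at most $r\sigma^2R^2$. Apply Lemma 5 to each column of $x_j$ and take a union bound. Whp,
$$\max_{j\in J}\|V_I^*Bx_j\|\le b:=\sqrt{2r}\,\sigma R.$$

Now condition on $V_I$. The matrices $y_j=V_I^*Bx_j\mathbf 1\{\|V_I^*Bx_j\|\le b\}$ are i.i.d., and their marginals have $L^p$ norm at most $K\|V_I\|/\sqrt n$. Pad them with zeros to have $k=rm$ rows, and add independent copies to reach $N=4rm$. Lemma 6 shows that whp, uniformly in the choice of $I$,
$$\|V_I^*BV_J\|\le h:=C_{p,r}\,\sigma(R+\|V\|).$$

We finish by the standard decoupling argument. Let $F=V^*BV-\operatorname{diag}(x_i^*Bx_i)$, and let $F_{IJ}$ be its $(I,J)$ block extended by zeros. For a uniformly random partition, $F=4\mathbb E_IF_{IJ}$ and $\|F_{IJ}\|\le\|F\|$. So if $\|F\|>8h$, then $\|F_{IJ}\|>h$ for at least one eighth of the partitions. By Fubini's theorem, $\|F\|\le8h$ whp.

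For $B=1$ this gives $\|V\|^2-R^2\le8C_{p,r}\sigma(R+\|V\|)$, which is the first claim. Substituting it into $h$ gives the second. ∎

In particular, $\|H_m\|\le C$ whp for $m\le n$.

**Lemma 8.** Let $x$ be admissible with $\|x\|\le b_n\to0$. Let $(x_i,\phi_i)$ be i.i.d., with $\phi_i$ Hermitian and uniformly bounded. If $cn\le m\le n$, then
$$\Big\|\sum_{i\le m}x_i\phi_ix_i^*-m\mathbb E[x\phi x^*]\Big\|\to0\quad\text{in probability}.$$

*Proof.* Replacing $x$ by $x\phi_\pm^{1/2}$, we may assume $\phi=1$. The matrix $\Sigma=n\mathbb Exx^*$ has trace at most $rnb_n^2$. Its spectral projection $\Pi$ for $(b_n,\infty)$ thus has rank at most $rnb_n$. Lemma 6, with $k=\lceil rnb_n+\sqrt n\rceil$, proves the claim for $\Pi x$.

The marginals of $(1-\Pi)x$ have $L^2$ norm at most $\sqrt{b_n/n}$. By interpolation, their $L^{1+p/2}$ norms are $o(n^{-1/2})$. Lemma 7 therefore applies to $(1-\Pi)x$ with exponent $1+p/2$ and arbitrarily small $R$ and $K$. Hence $\|(1-\Pi)V\|\to0$ in probability. Since $\|V\|\le C$ whp and $\|\Sigma-\Pi\Sigma\Pi\|\le b_n$, the lemma follows. ∎

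## 3. The global law

Put $D(Z)=s-x^*Zx$. It is invertible exactly when $1-ZW$ is, and then
$$t(Z)=xD(Z)^{-1}x^*,\qquad (1-ZW)^{-1}=1+Zt(Z),\qquad D(Z)^{-1}=s+sx^*(1-ZW)^{-1}Zxs.\tag{2}$$
We also have
$$t(Z_1)-t(Z_2)=t(Z_1)(Z_1-Z_2)t(Z_2),\qquad \operatorname{Im}t=t(\operatorname{Im}Z)t^*=t^*(\operatorname{Im}Z)t.\tag{3}$$

Suppose $\|Z\|\le C$ and $-\operatorname{Im}Z\succeq c$. Then $\operatorname{Im}Z^{-1}\succeq c/C^2$, so $(1-ZW)^{-1}Z=(Z^{-1}-W)^{-1}$ is bounded. By (1) and (2), so are $D(Z)^{-1}$ and $T(Z)$.

Fix $z$ with $\eta=\operatorname{Im}z>0$. Let $1\le m\le n$ and $\tau=m/n$. Call $Z$ an **approximate solution** if
$$\|Z\|\le C,\qquad -\operatorname{Im}Z\succeq c,\qquad Z^{-1}=z-A-\tau T(Z)+o(1).$$

**Lemma 9.**

(a) For fixed $f\in C_0(\mathbb R)$ and $\varepsilon>0$, uniformly over deterministic unit vectors $u,v$,
$$\mathbb P\big(|u^*(f(H_m)-\mathbb Ef(H_m))v|>\varepsilon\big)=o(1/n).$$

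(b) $M=\mathbb E(z-H_m)^{-1}$ is an approximate solution.

(c) Any two approximate solutions differ by $o(1)$.

*Proof.* (a) Let $G=(z-H_m)^{-1}$, and let $G_k$ be the resolvent with $W_k$ removed. Woodbury's identity gives
$$G-G_k=G_kx_k(s_k-x_k^*G_kx_k)^{-1}x_k^*G_k.\tag{4}$$
By (2), the middle factor equals $s_k+s_kx_k^*Gx_ks_k$, so its norm is at most $1+R^2/\eta$. Apply Lemma 5 to $\xi_k=u^*(G-G_k)v$. This proves (a) for $f(\lambda)=(z-\lambda)^{-1}$ and its conjugate. As $z$ varies, these functions span a dense subspace of $C_0(\mathbb R)$.

(b) Since $\|H_m\|\le C$ whp, we have $-\operatorname{Im}M=\eta\,\mathbb EGG^*\succeq c$. Taking expectations in $(z-H_m)G=1$ gives
$$1=(z-A)M-m\,\mathbb E\big[x_1(s_1-x_1^*G_1x_1)^{-1}x_1^*G_1\big].$$
By (4), $\|\mathbb EG_1-M\|\le C/n$. Applying (a) conditionally on $x_1$, we find that
$$\phi=(s_1-x_1^*G_1x_1)^{-1}-(s_1-x_1^*Mx_1)^{-1}$$
tends to zero in probability. It is also bounded. As $G_1$ is independent of $x_1$, Hölder's inequality as in (1) gives $n\|\mathbb E[x_1\phi x_1^*G_1]\|\to0$. Thus $1=(z-A-\tau T(M))M+o(1)$. Since $\|M^{-1}\|\le1/c$, this proves (b).

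(c) Put $\Lambda_j=-\operatorname{Im}Z_j$ and $t_j=t(Z_j)$ for $j=1,2$. We have
$$\Lambda_j=Z_j(\operatorname{Im}Z_j^{-1})Z_j^*=Z_j^*(\operatorname{Im}Z_j^{-1})Z_j.$$
Take imaginary parts in the equation and use (3). For large $n$,
$$m\mathbb E[Z_1t_1\Lambda_1t_1^*Z_1^*]\preceq\Lambda_1-\tfrac\eta2Z_1Z_1^*\preceq(1-c')\Lambda_1,$$
and likewise $m\mathbb E[Z_2^*t_2^*\Lambda_2t_2Z_2]\preceq(1-c')\Lambda_2$.

Subtracting the two equations shows that $\Delta=Z_1-Z_2$ satisfies
$$\Delta=m\mathbb E[Z_1t_1\Delta t_2Z_2]+o(1).$$
For $\theta=\|\Lambda_1^{-1/2}\Delta\Lambda_2^{-1/2}\|$, the Cauchy–Schwarz inequality now gives $\theta\le(1-c')\theta+o(1)$. ∎

## 4. Excluding outliers

Call a real sequence $E=E_n$ **$L$-regular** if, for large $n$, there are a deterministic invertible Hermitian $Z$ and a deterministic $Y\succeq0$ such that, with $t=t(Z)$,
$$|E|,\ \|Z\|,\ \|Y\|\le L,\qquad \|D(Z)^{-1}\|\le L\ \text{ almost surely},$$
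$$Z^{-1}=E-A-T(Z)+o(1),\qquad \mathcal L[Y]:=Z^{-1}YZ^{-1}-n\mathbb E[tYt]\succeq\tfrac12 .$$

**Proposition 10.** There is $\gamma>0$, depending only on $L$ and the constants of the model, such that if $E$ is $L$-regular, then whp $H$ has no eigenvalue in $[E-\gamma,E+\gamma]$.

Consequently, if every sequence $E_n\in F_n$ is $L$-regular, then whp $H$ has no eigenvalue in $F_n$. Indeed, $F_n$ is covered by boundedly many such intervals.

*Proof.* The equation and (1) give $\|Z^{-1}\|\le C$. Replace $A-E$ by $-Z^{-1}-T(Z)$, which changes $H-E$ by $o(1)$. We may thus assume
$$E=0,\qquad A+T(Z)=-Z^{-1}.\tag{5}$$

**Step 1: solutions near $(z,\tau)=(0,1)$.** The map $\mathcal K[B]=n\mathbb E[ZtBtZ]$ is completely positive, and $Y-\mathcal K[Y]\succeq Z^2/2\succeq c$. Telescoping gives $\sum_{j\ge0}\mathcal K^j[1]\preceq Y/c$. A completely positive map attains its norm at the identity. Hence
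$$\mathcal L^{-1}[B]=\sum_{j\ge0}\mathcal K^j[ZBZ],\qquad\|\mathcal L^{-1}\|\le C,\qquad\mathcal L^{-1}[1]\succeq c.$$

The function $F(Z',z,\tau)=Z'^{-1}+A+\tau T(Z')-z$ is analytic and bounded on a complex ball of radius $c$ about $(Z,0,1)$. At the center it vanishes, and its $Z'$-derivative is $-\mathcal L$. By Cauchy's estimates there is a constant $\kappa>0$ such that $Z'\mapsto Z'+\mathcal L^{-1}[F(Z',z,\tau)]$ contracts a small ball about $Z$ whenever $|z|,|\tau-1|\le4\kappa$.

The fixed point $Z_\tau(z)$ is bounded and analytic in $(z,\tau)$, and it is Hermitian when both are real. Also $Z_1(0)=Z$ and $\partial_zZ_1(0)=-\mathcal L^{-1}[1]\preceq-c$. After decreasing $\kappa$, Cauchy's estimates give, for real $\tau$ and $\operatorname{Im}z>0$,
$$-\operatorname{Im}Z_\tau(z)\succeq c\operatorname{Im}z,\qquad\|Z_\tau(0)-Z\|\le C|\tau-1|.\tag{6}$$

**Step 2: a weak gap.** Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $[-\kappa,\kappa]$, and zero outside $[-2\kappa,2\kappa]$. Put $\psi(\lambda)=(\chi(\lambda)-1)/\lambda$, which lies in $C_0(\mathbb R)$. We claim that for $\tau=m/n\in[1-\kappa,1]$,
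$$\|\mathbb E\chi^2(H_m)\|\to0,\qquad\|\mathbb E\psi(H_m)-Z_\tau(0)\|\to0.\tag{7}$$

Take any unit vectors $v_n$. The expected spectral measures of $H_m$ at $v_n$ are tight. Every subsequence has a further subsequence along which they converge to some $\nu$, and $v_n^*Z_\tau(z)v_n$ converges to an analytic function $h$ on $|z|<4\kappa$.

By (6) and Lemma 9(b,c), $h$ equals the Cauchy transform of $\nu$ on the upper half-disc. It is real on the diameter. Stieltjes inversion gives $\nu((-4\kappa,4\kappa))=0$. Therefore $\int\chi^2d\nu=0$ and $\int\psi\,d\nu=h(0)$. The matrices in (7) are Hermitian, so (7) follows.

**Step 3: estimates for one block.** Fix a small $\delta<\kappa$. Partition $\{1,\dots,n\}$ into blocks of sizes between $\delta n/2$ and $\delta n$. From now on, the constants in $O(\cdot)$ do not depend on $\delta$. Put
$$B=YZ^{-1},\qquad\Gamma=B^*T(Z)+n\mathbb E[tYt].$$
For a block $I$, put
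$$V=(x_i)_{i\in I},\quad H^I=H-\sum_{i\in I}W_i,\quad P=\chi(H^I),\quad Q=\psi(H^I).$$
The matrices $P,Q$ are bounded and independent of the samples in $I$. Write $D_i=s_i-x_i^*Zx_i$ and $t_i=x_iD_i^{-1}x_i^*$. We claim that whp, for all blocks, $\|V\|\le C$ and
$$V^*QV=\operatorname{diag}(x_i^*Zx_i)+O(\sqrt\delta),\qquad V^*BQV=\operatorname{diag}(x_i^*Yx_i)+O(\sqrt\delta),\tag{8}$$
$$\|V^*P\|+\|V^*BP\|=O(\sqrt\delta),\tag{9}$$
$$\sum_{i\in I}P(B^*t_i+t_iYt_i)P=\frac{|I|}nP\Gamma P+o(1).\tag{10}$$
There are at most $2/\delta$ blocks, so it suffices to treat one.

Lemma 7, applied conditionally on $H^I$, bounds $\|V\|$ and the off-diagonal parts in (8). For the diagonal parts, apply Lemma 9(a) conditionally on $x_i$, testing against the columns of $x_i$ and $B^*x_i$. The failure probability is $o(1/n)$, so we may take a union bound over $i$. Since $\mathbb EQ=Z+O(\delta)+o(1)$ by (6) and (7), and $BZ=Y$, we obtain (8).

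The same argument with $f=\chi^2$ shows that the $2d\times r$ matrices
$$y_i=\begin{pmatrix}Px_i\\PB^*x_i\end{pmatrix}$$
satisfy $\max_{i\in I}\|y_i\|\le b_n$ whp, for some deterministic $b_n\to0$. Condition on $P$ and apply Lemma 8 to $y_i\mathbf 1\{\|y_i\|\le b_n\}$ with each of the weights
$$1,\qquad D_i^{-1},\qquad D_i^{-1}x_i^*Yx_iD_i^{-1}.$$
By (1), the truncation changes the conditional mean of each sum by at most $C\,\mathbb P(\|y_i\|>b_n\mid P)^{1-2/p}$, which tends to zero in probability. The first weight gives (9), because $|I|\,\mathbb Exx^*\preceq\delta K^2$. The other two give (10).

**Step 4: an identity for eigenvectors.** Work on the event of Step 3. Suppose that $Hu=\lambda u$ with $\|u\|=1$ and $|\lambda|\le\delta$. Fix a block, and put
$$\mathsf s=\operatorname{diag}(s_i),\qquad\mathsf D=\operatorname{diag}(D_i),\qquad w=\mathsf sV^*u.$$
Since $1=P-QH^I$ and $H^Iu=\lambda u-Vw$,
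$$u=Pu+QVw+O(\delta).\tag{11}$$
Multiply by $V^*$ and use (8). This gives $(\mathsf D+O(\sqrt\delta))w=V^*Pu+O(\delta)$. As $\|\mathsf D^{-1}\|\le L$, for small $\delta$ we obtain from (9) and (11) that
$$w=\mathsf D^{-1}V^*Pu+O(\delta),\qquad \|w\|+\|u-Pu\|=O(\sqrt\delta).$$
Multiplying (11) by $V^*B$ instead gives
$$V^*Bu=V^*BPu+\operatorname{diag}(x_i^*Yx_i)\,w+O(\delta).$$
Both $V^*Bu$ and $w$ are $O(\sqrt\delta)$. Taking their inner product and using (10), we find for large $n$ that
$$
\begin{aligned}
u^*B^*\sum_{i\in I}W_iu=(V^*Bu)^*w
&=\sum_{i\in I}u^*P(B^*t_i+t_iYt_i)Pu+O(\delta^{3/2})\\
&=\frac{|I|}n\,u^*\Gamma u+O(\delta^{3/2}).
\end{aligned}
$$
Summing over the blocks gives $u^*B^*(H-A)u=u^*\Gamma u+O(\sqrt\delta)$. By (5), $B^*A+\Gamma=-\mathcal L[Y]$. Hence
$$\tfrac12\le u^*\mathcal L[Y]u=-\lambda\,u^*B^*u+O(\sqrt\delta)=O(\sqrt\delta).$$
This is impossible when $\delta$ is a small enough constant. Take $\gamma=\delta/2$, which allows for the initial $o(1)$ change of $A$. ∎

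## 5. Proof of Theorem 1

Fix $b\ge\sqrt\rho$, and put
$$x=n^{-1/2}X\,\mathbf 1\{\|X\|^2/n\le\rho+b\},\qquad S_{(b)}=\sum_ix_ix_i^*.$$
Then $x$ is admissible, $\|x\|^2\to\rho$ in probability, and $n\mathbb Exx^*=1+o(1)$ by (1).

For $z\notin[\lambda_-,\lambda_+]$, let $\alpha$ be the root of $\Phi(\alpha)=z$ with $|\alpha|>\sqrt\rho$. The Cauchy transform of the Marchenko–Pastur law $\mu_\rho$ is $g(z)=1/(\rho+\alpha)$. Take the scalar matrix $Z=g(z)$. Whenever $D(Z)=1-\|x\|^2/(\rho+\alpha)$ is bounded away from zero, (1) gives
$$T(Z)=1+\frac\rho\alpha+o(1)=z-Z^{-1}+o(1),\qquad \mathcal L[1]=(\rho+\alpha)^2\Big(1-\frac\rho{\alpha^2}\Big)+o(1).\tag{12}$$

**The bulk.** For $\operatorname{Im}z>0$, (12) shows that $Z$ is an approximate solution. By Lemma 9 and density, for $f\in C_0(\mathbb R)$ and $\varepsilon>0$,
$$\sup_{\|v\|=1}\mathbb P\Big(\Big|v^*f(S_{(b)})v-\int f\,d\mu_\rho\Big|>\varepsilon\Big)=o(1/n).\tag{13}$$
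The same holds with one sample omitted.

Applying (13) to the coordinate vectors gives the Marchenko–Pastur law for $S_{(b)}$. The law for $S$ follows, because $S-S_{(b)}$ has expected rank $o(n)$. In particular,
$$\lambda_{\max}(S)\ge\Phi(\sqrt\rho)-o_{\mathbb P}(1).\tag{14}$$

**Absence of outliers.** If $E>\Phi(b)$, then $\alpha>b$. If $\rho\le1$ and $E<\lambda_-$, then $\rho+\alpha<0$. On compact subsets of either range, $D(Z)$ is bounded away from zero. By (12), these points are $L$-regular, with $Y$ a large multiple of the identity.

For $\rho\le1$, Proposition 10 gives $\lambda_{\min}(S)\ge\lambda_{\min}(S_{(b)})\ge\lambda_--o_{\mathbb P}(1)$. Together with the bulk law, this proves part 3.

At the upper edge, $\|S_{(b)}\|\le C$ whp, and $S=S_{(b)}$ when $a\le b$. So Proposition 10 gives
$$\mathbb P\big(a\le b,\ \lambda_{\max}(S)>\Phi(b)+\varepsilon\big)\to0.\tag{15}$$

**Long samples create outliers.** Let $b>\sqrt\rho$, $E=\Phi(b)$ and $S'=S_{(\sqrt\rho)}$. Fix $E'\in(\lambda_+,E)$. Whp, $\operatorname{spec}S'\subset[0,E']$. Choose $f\in C_0(\mathbb R)$ equal to $1/(E-\lambda)$ on $[0,E']$.

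For each $i$ with $X_i\ne0$, apply (13) to $S'$ with the $i$th sample omitted and with $v=X_i/\|X_i\|$. Then take a union bound. A sample with $\|X_i\|^2/n\ge\rho+b+\varepsilon$ does not occur in $S'$. So whp every such sample satisfies
$$\frac1nX_i^*(E-S')^{-1}X_i\ge(\rho+b+\varepsilon)\Big(\frac1{\rho+b}-o(1)\Big)>1.$$
This forces $\lambda_{\max}(S'+X_iX_i^*/n)>E$. Since $S\succeq S'+X_iX_i^*/n$,
$$\mathbb P\big(a\ge b+\varepsilon,\ \lambda_{\max}(S)\le\Phi(b)\big)\to0.\tag{16}$$

The function $\Phi$ is strictly increasing and $1$-Lipschitz on $[\sqrt\rho,\infty)$. Applying (14)–(16) on a finite grid of values of $b$ proves part 2, and with it the "if" direction of part 1. The "only if" direction follows from (16). ∎

## 6. Proofs of Theorems 2–4

**Lemma 11.** Let $\nu$ be a finite measure on Hermitian matrices $W$ of norm at most $R^2$. Let $Z(z)=\int(z-\lambda)^{-1}\Omega(d\lambda)$, where $\Omega$ is a positive matrix measure of total mass $1$. Suppose $Z^{-1}=z-A-\int t(Z)\,d\nu$ on the upper half-plane.

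If $\operatorname{dist}(E,\operatorname{supp}\Omega)\ge\varepsilon$, then the equation holds at $E$. Moreover, $Z=Z(E)$ and $Y=-Z'(E)$ satisfy
$$\|Z\|\le\varepsilon^{-1},\qquad0\preceq Y\preceq\varepsilon^{-2},\qquad\|(1-ZW)^{-1}\|\le C_{\varepsilon,R}\ \ \nu\text{-a.e.},$$
and $Z^{-1}YZ^{-1}-\int tYt\,d\nu=1$.

*Proof.* The first two bounds are immediate. For fixed $W$, the function $t(Z(z))$ is analytic with nonpositive imaginary part, and $i\eta\,(t(Z(i\eta))-W)\to W^2$ as $\eta\to\infty$. By the Nevanlinna representation,
$$t(Z(z))=W+\int\frac{\Theta_W(d\lambda)}{z-\lambda},$$
where $\Theta_W$ is a positive matrix measure of total mass $W^2$.

Put $\Theta=\int\Theta_W\,d\nu$ and $J=(E-\varepsilon,E+\varepsilon)$. The function $\int t\,d\nu=z-A-Z(z)^{-1}$ extends meromorphically across $J$, with Hermitian values there. So $\Theta$ is purely atomic on $J$.

Let $\lambda\in J$. The function $Z(z)\int t\,d\nu=Z(z)(z-A)-1$ has no pole at $\lambda$, so $Z(\lambda)\Theta(\{\lambda\})=0$. By positivity, $Z(\lambda)\Theta_W(\{\lambda\})=0$ for almost every $W$. The identity $t=W+WZt$ then gives
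$$\Theta_W(\{\lambda\})=WZ(\lambda)\Theta_W(\{\lambda\})=0.$$
Thus $\Theta(J)=0$, and $\|t(Z(E+i\eta))\|\le R^2+R^4/\varepsilon$ almost everywhere.

Letting $\eta\downarrow0$ in $(1-ZW)^{-1}=1+Zt$ gives the third bound. The equation therefore extends analytically to $E$. Differentiating it with (3) gives the last identity. ∎

### Proof of Theorem 2

Uniqueness is the calculation in Lemma 9(c) with no error terms.

For existence, fix $n$ and let $\omega$ be an independent uniform unit vector in $\mathbb C^N$. Consider the model with deterministic part $A\otimes1$ and $nN$ independent copies of $W\otimes\omega\omega^*$. As $N\to\infty$, the matrix $x\otimes\omega$ is admissible, since its marginals have $L^6$ norm $O(N^{-1/2})$.

By unitary invariance, the expected spectral resolution of this model has the form $\Omega_N\otimes1$. The measures $\Omega_N$ are tight by Lemma 7. The map $T$ of this model sends $Z\otimes1$ to $T(Z)\otimes1$. By Lemma 9(b), the Cauchy transform $Z(z)$ of a subsequential limit $\Omega$ solves (D). Put $\mu_n=d^{-1}\operatorname{tr}\Omega$, which has the same support as $\Omega$.

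Now let $n\to\infty$. From (D) and (3), $\operatorname{Im}Z^{-1}\succeq\eta$. By (1) and (2), $\|Z^{-1}\|\le C$, and hence $-\operatorname{Im}Z\succeq\eta ZZ^*\succeq c$. Lemma 9(b,c) gives $\|\mathbb E(z-H)^{-1}-Z(z)\|\to0$.

Finally, $\|H\|\le C$ whp. Apply Lemma 11 with $\nu$ equal to $n$ times the law of $W$. With (2), it shows that all points of $[-C,C]$ at distance at least $\varepsilon$ from $\operatorname{supp}\mu_n$ are $L$-regular for a common $L$. Proposition 10 finishes the proof. ∎

### Proof of Theorem 3

The deformed Marchenko–Pastur law has Cauchy transform $d^{-1}\operatorname{tr}Z(z)$, where
$$Z=(z-\beta\Sigma)^{-1},\qquad\beta=(1-n^{-1}\operatorname{tr}\Sigma Z)^{-1}.$$
Here $\beta(z)$ is analytic on the upper half-plane, $\operatorname{Im}\beta\le0$, and $\beta\to1$ at infinity. (In the notation of [BS], $\beta=-z\underline m(z)$.) Thus $Z$ is the Cauchy transform of a positive matrix measure of mass $1$ with the same support as this law.

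Let $|E|\le C$ be at distance at least $\varepsilon$ from the support. Then $Z=Z(E)$ and $Y=-Z'(E)\succeq0$ are bounded. So are $\beta(E)$ and $\beta'(E)$, because $\beta=1+(z\operatorname{tr}Z-d)/n$. Differentiation gives
$$Y=Z^2(1-\beta'\Sigma),\qquad Z^{-1}YZ^{-1}-\beta^2\,\frac{\operatorname{tr}\Sigma Y}{n}\,\Sigma=1.$$

By the hypothesis and a diagonal argument, there is an event of probability $o(1/n)$ outside which $X^*\Sigma^kX=\operatorname{tr}\Sigma^{k+1}+o(n)$ uniformly, for each fixed $k$. Put $x=0$ on this event and $x=X/\sqrt n$ elsewhere. Then $x$ is admissible, $S=\sum_ix_ix_i^*$ whp, and $n\mathbb Exx^*=\Sigma+o(1)$ by (1).

The spectrum of $E-\beta\Sigma$ lies in $\{\varepsilon\le|\lambda|\le C\}$. Approximating $1/\lambda$ there by polynomials shows that, uniformly off the exceptional event,
$$x^*Zx=n^{-1}\operatorname{tr}\Sigma Z+o(1),\qquad x^*Yx=n^{-1}\operatorname{tr}\Sigma Y+o(1).$$
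So $D(Z)^{-1}=\beta+o(1)$ off this event, and $D(Z)=1$ on it. By (1), $T(Z)=\beta\Sigma+o(1)$ and $\mathcal L[Y]=1+o(1)$. Thus $E$ is $L$-regular, and Proposition 10 applies. ∎

### Proof of Theorem 4

Fix Hermitian $l\times l$ matrices $b_0,\dots,b_k$. Put
$$H=b_0\otimes1+\sum_{j=1}^kb_j\otimes S_j,\qquad\mathsf h=b_0\otimes1+\sum_{j=1}^kb_j\otimes\pi_j.$$
The $m$th free cumulant of $\pi_j$ is $\rho^{m-1}$. By additivity of the operator-valued $R$-transform [Sp], the function $\zeta(z)=(\mathrm{id}\otimes\varphi)(z-\mathsf h)^{-1}$ satisfies
$$\zeta^{-1}=z-b_0-\sum_jt_j,\qquad t_j=b_j(1-\rho\zeta b_j)^{-1}.$$
This is the equation of Lemma 11 with $\nu=\rho^{-1}\sum_j\delta_{\rho b_j}$. So for $E$ at distance at least $\varepsilon$ from $\operatorname{spec}\mathsf h$, the inverses $(1-\rho\zeta(E)b_j)^{-1}$ are bounded, and $y=-\zeta'(E)$ satisfies
$$\zeta^{-1}y\zeta^{-1}-\rho\sum_jt_jyt_j=1.$$

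Let $\xi_1,\dots,\xi_k$ be independent copies of $X/\sqrt n$. By the norm hypothesis and (M), their Gram matrix is $\rho\cdot1+o(1)$ outside an event of probability $o(1/n)$. Set them to zero on that event. Whp this does not change $H$.

The summands of $H$ are copies of $W=UbU^*$, where $U=(1\otimes\xi_1,\dots,1\otimes\xi_k)$ and $b=\operatorname{diag}(b_1,\dots,b_k)$. Diagonalizing $b$ writes $W=xsx^*$ with $x$ admissible. Since $t(Z)=Ub(1-U^*ZUb)^{-1}U^*$, (1) gives
$$T(\zeta\otimes1)=\sum_jt_j\otimes1+o(1),\qquad n\mathbb E[t(y\otimes1)t]=\rho\sum_jt_jyt_j\otimes1+o(1).$$
Thus bounded $E$ as above are $L$-regular. By Proposition 10, whp $\operatorname{spec}H\subset\operatorname{spec}\mathsf h+[-\varepsilon,\varepsilon]$.

The linearization theorem of Haagerup and Thorbjørnsen [HT] says that these inclusions, for all Hermitian coefficients and all $\varepsilon$, imply $\limsup\|q(S_1,\dots,S_k)\|\le\|q(\pi_1,\dots,\pi_k)\|$. We apply it along subsequences on which the inclusions hold eventually, almost surely, for a countable dense set of coefficients.

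For $\operatorname{Im}z>0$, the same computation shows that $\zeta(z)\otimes1$ is an approximate solution. By Lemma 9 and the bound $\|H\|\le C$ whp, the normalized trace moments of $H$ converge in probability to those of $\mathsf h$. Each moment is a polynomial of fixed degree in the entries of the $b_j$, so the convergence extends to non-Hermitian coefficients.

Given a word $j_1,\dots,j_m$, take $b_0=0$ and $b_j=\sum_{i:j_i=j}e_{i,i+1}$, with matrix units indexed modulo $m$. The $m$th moment is then $d^{-1}\operatorname{tr}(S_{j_1}\cdots S_{j_m})$. So all mixed moments converge, and faithfulness of $\varphi$ gives the matching lower bound on norms. ∎

## References

- [ABI] N. Alon, L. Babai, A. Itai, *A fast and simple randomized parallel algorithm for the maximal independent set problem*, J. Algorithms 7 (1986).
- [ALPT] R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann, *Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles*, J. Amer. Math. Soc. 23 (2010).
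- [AZ] P. Abdalla, N. Zhivotovskiy, *Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails*, J. Eur. Math. Soc. 28 (2026).
- [BS] Z. Bai, J. Silverstein, *No eigenvalues outside the support of the limiting spectral distribution of large-dimensional sample covariance matrices*, Ann. Probab. 26 (1998).
- [BvH] T. Brailovskaya, R. van Handel, *Universality and sharp matrix concentration inequalities*, Geom. Funct. Anal. 34 (2024).
- [BY] Z. Bai, Y. Yin, *Limit of the smallest eigenvalue of a large dimensional sample covariance matrix*, Ann. Probab. 21 (1993).
- [CD] M. Capitaine, C. Donati-Martin, *Strong asymptotic freeness for Wigner and Wishart matrices*, Indiana Univ. Math. J. 56 (2007).
- [CL] G. Chen, X. Lyu, *Tracy–Widom law for sample covariance matrices under quadratic form concentration*, arXiv:2610.41416.
- [CT] D. Chafaï, K. Tikhomirov, *On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence*, Probab. Theory Related Fields 170 (2018).
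- [FMPW] Z. Fan, R. Ma, E. Paquette, Z. Wang, *Anisotropic local law for non-separable sample covariance matrices*, arXiv:2602.17960.
- [Fr] D. Freedman, *On tail probabilities for martingales*, Ann. Probab. 3 (1975).
- [GLPT] O. Guédon, A. Litvak, A. Pajor, N. Tomczak-Jaegermann, *On the interval of fluctuation of the singular values of random matrices*, J. Eur. Math. Soc. 19 (2017).
- [HT] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).
- [JMSW] M. Jirak, S. Minsker, Y. Shen, M. Wahl, *Concentration and moment inequalities for sums of independent heavy-tailed random matrices*, arXiv, July 2024.
- [MM] R. Ma, T. Misiakiewicz, *The anisotropic local law for sample covariance matrices under quadratic-form concentration*, arXiv:2609.09440.
- [MP] S. Mendelson, G. Paouris, *On the singular values of random matrices*, J. Eur. Math. Soc. 16 (2014).
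- [Sp] R. Speicher, *Combinatorial theory of the free product with amalgamation and operator-valued free probability theory*, Mem. Amer. Math. Soc. 132 (1998).
- [Ti] K. Tikhomirov, *Sample covariance matrices of heavy-tailed distributions*, Int. Math. Res. Not. (2018); arXiv:1606.03557.
- [YBK] Y. Yin, Z. Bai, P. Krishnaiah, *On the limit of the largest eigenvalue of the large dimensional sample covariance matrix*, Probab. Theory Related Fields 78 (1988).
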